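\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dist}{\mathrm{dist}}

\title{Simplicial spheres with superlinear diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the linear Hirsch conjecture fails for simplicial spheres. Specifically, for every $d\geq 2$ and all sufficiently large $n$, we construct a PL $(d-1)$-sphere with $n$ vertices whose facet-ridge graph has diameter at least $dn/8$. When $d$ is a power of two, the diameter is at least $(d/4-o(1))n$. To our knowledge, the previous record, taken over all dimensions, was about $10n/9$. Our spheres also show that the Hirsch bound fails already in dimension $7$, where it is exceeded by a factor approaching $2$.
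\end{abstract}

\section{Introduction}
This paper concerns the question of how far apart two facets of a simplicial sphere can be.

The \emph{facet-ridge graph} of a pure simplicial complex has the facets as its nodes, and two facets are adjacent if they share a ridge. The \emph{diameter} of the complex is the diameter of this graph. For the boundary of a simplicial polytope, it is the usual diameter of the dual simple polytope. We write $H(d,n)$ for the largest diameter of a PL $(d-1)$-sphere with $n$ vertices.

The Hirsch conjecture asserted that the boundary of a simplicial $d$-polytope with $n$ vertices has diameter at most $n-d$. Mani and Walkup \cite{MW} disproved its analog for spheres in 1980, and Santos \cite{Santos12} disproved the conjecture itself in 2012. The known counterexamples exceed the bound only slightly, and so they leave open the following problem, the version for spheres of the \emph{linear Hirsch conjecture}. We refer to \cite{KimSantos,Santos13} for its history.

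\begin{problem}\label{prob:linear}
Is there a constant $C$ such that $H(d,n)\leq Cn$ for all $d$ and $n$?
\end{problem}

The upper bounds of Larman \cite{Larman} and of Kalai and Kleitman \cite{KK} extend to spheres and give $H(d,n)\leq 2^{d-1}n$ and $H(d,n)\leq n^{1+\log_2 d}$; see \cite{EHRR}. Thus $H(d,n)$ is linear in $n$ for each fixed $d$, and the issue is how the coefficient depends on $d$. A conjecture of H\"ahnle (see \cite{Santos13}) would imply that $H(d,n)\leq d(n-1)$.

The lower bounds are much smaller. Classical constructions give $H(d,n)\geq\frac{d-1}{d}n-O(d)$; see \cite{KimSantos}. Matschke, Santos, and Weibel \cite{MSW} found polytopes of diameter about $\frac{21}{20}n$. Criado and Santos \cite{CS22} found non-Hirsch $8$-spheres with $18$ vertices, and joins and connected sums of these have diameter about $\frac{10}{9}n$. Large diameters are known for objects that need not be spheres. Pseudomanifolds can have diameter $\Theta(n^{d-1})$ for fixed $d$ \cite{CS17}, and the connected layer families of Eisenbrand, H\"ahnle, Razborov, and Rothvo{\ss} \cite{EHRR} can have length $\Omega(n^2/\log n)$. We know of no earlier superlinear lower bound for spheres or for manifolds.

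We answer Problem \ref{prob:linear} in the negative. The following statements are all consequences of Theorem \ref{thm:main}.
\begin{enumerate}
\item For every $d\geq 2$ and all sufficiently large $n$, $H(d,n)\geq dn/8$. This is within a constant factor of the bound conjectured by H\"ahnle.
\item If $d$ is a power of two, then $H(d,n)\geq (d/4-o(1))n$ as $n\to\infty$. In particular, there are $3$-spheres of diameter at least $(1-o(1))n$ and $7$-spheres of diameter at least $(2-o(1))n$.
\end{enumerate}
We do not claim that these spheres are polytopal, and the linear Hirsch conjecture for polytopes is not settled here.

Our use of unions of pairs is partly inspired by the work of Novik and Zheng \cite{NZ} on transversal numbers. They start from Gale's evenness condition, according to which unions of pairs $\{i,i+1\}$ are facets of a cyclic polytope, and they vary it: the pairs are confined to prescribed intervals, or a pair is replaced with a longer interval. To obtain spheres, they first prescribe facets that force the desired behavior and then complete these facets to a sphere. Our construction has a similar outline. Take two cycles with vertices $x_i$ and $y_j$, and keep those facets
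\[
\{x_i,x_{i+1},y_j,y_{j+1}\}
\]
of their join for which $i-j$ lies in a prescribed range. We call the resulting complex a \emph{band}. A step to an adjacent facet changes $i-j$ by one, so a band takes a long time to cross. Moreover, both cycles lie on both sides of the band. Their vertices can therefore be used again, with new partners, in the next band.

We form bands from long tubes cut out of an arbitrary sphere of large diameter, and we stack these bands inside a sphere of about twice the dimension. This doubles the ratio of the diameter to the number of vertices, and so the ratio grows linearly with the dimension. The order in which the tubes are paired is modeled on the case of rank two of the construction in \cite{EHRR}. The stack is completed to a sphere by a theorem of Adiprasito and Pat\'akov\'a \cite{AP}.

The paper is organized as follows. Section 2 reviews the necessary facts on simplicial complexes and PL topology, and introduces marked spheres. Section 3 is about a single band. In Section 4, we stack many bands and embed the stack in a sphere. Section 5 contains the proof of the main theorem. Section 6 lists some open problems.

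\section{Preliminaries}
\subsection{Simplicial complexes and diameters}
We denote by $\|\Delta\|$ the geometric realization of a simplicial complex $\Delta$, and by $\Delta*\Gamma$ the join of two complexes with disjoint vertex sets. For a face $F$, we write $\partial F$ for the complex of its proper subsets. If $\Delta$ is pure, then its faces of codimension one are called \emph{ridges}, and $\dist_\Delta$ denotes the distance in the facet-ridge graph. A function on the set of facets is \emph{$1$-Lipschitz} if its values on adjacent facets differ by at most one.

Two operations will be used to adjust the dimension and the number of vertices. The first is the suspension. The second is \emph{stacking}, that is, the stellar subdivision of a facet. Both take PL spheres to PL spheres. Neither decreases the diameter, because in both cases the natural map from new facets to old facets is onto and takes adjacent facets to equal or adjacent ones.

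\subsection{PL topology}
We refer to \cite{RS} for background. Recall that every subpolyhedron of a compact polyhedron is the zero set of a nonnegative PL function. Recall also that any two orientation-preserving PL homeomorphisms of a circle are PL isotopic.

We need two further results. The first is the disc theorem \cite[Theorem 3.34]{RS}, applied to one ball at a time.

\begin{theorem}\label{thm:disc}
Let $m\geq 2$, let $M$ be a closed connected oriented PL $m$-manifold, and let $A$ be a finite disjoint union of oriented PL $m$-balls. If $f,g:A\to M$ are orientation-preserving PL embeddings, then there is a PL homeomorphism $h$ of $M$ with $h\circ f=g$.
\end{theorem}

The second is the case of spheres of the main theorem of \cite{AP}.

\begin{theorem}[Adiprasito--Pat\'akov\'a]\label{thm:AP}
Let $K$ be a finite simplicial complex. If $\|K\|$ has a PL embedding in the $m$-dimensional sphere, then $K$ is a subcomplex of some PL $m$-sphere.
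\end{theorem}

The point of this theorem is that $K$ is not subdivided. We will not assume that the position of $K$ in the resulting sphere is related to the given embedding.

\subsection{Marked spheres}
Theorem \ref{thm:AP} gives no control on the number of new vertices. To make this number irrelevant, we work with a fixed sphere and lengthen some of its edges only at the very end.

\begin{definition}
A \emph{marked $(d-1)$-sphere} is a PL $(d-1)$-sphere $\Delta$ together with a nonempty set $E$ of edges, called \emph{marked edges}, and two facets $F^-$ and $F^+$, such that
\begin{enumerate}
\item the edges in $E$ and the facets $F^-$ and $F^+$ are pairwise disjoint, and
\item no edge of $\Delta$ joins a vertex of $F^-$ to a vertex of $F^+$.
\end{enumerate}
For $c\geq 1$, let $\Delta^c$ be obtained from $\Delta$ by subdividing each marked edge into a path with $c$ edges. Explicitly, a face that contains exactly $r$ marked edges is replaced with the join of the $r$ corresponding paths and the simplex on its remaining vertices. We use the same notation for subcomplexes of $\Delta$. The \emph{slope} of the marked sphere is
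\[
\liminf_{c\to\infty}\frac{\dist_{\Delta^c}(F^-,F^+)}{c\,|E|}.
\]
\end{definition}

The complex $\Delta^c$ is a PL sphere with $c|E|+O(1)$ vertices. Stacking supplies any missing number of vertices. Hence a marked $(d-1)$-sphere of slope at least $\lambda$ shows that
\begin{equation}\label{eq:slope}
\liminf_{n\to\infty}H(d,n)/n\geq\lambda.
\end{equation}
For example, take the cycle with vertices $1,2,\dots,8$, let $F^-=\{1,2\}$ and $F^+=\{5,6\}$, and mark the edges $\{3,4\}$ and $\{7,8\}$. This is a marked $1$-sphere of slope $1/2$.

\section{Bands}
Throughout Sections 3 and 4, we fix $d\geq 2$, a marked $(d-1)$-sphere $(\Delta,E,F^-,F^+)$, and an integer $\ell\geq 4$. In this section we define bands, show that they take long to cross, and determine their shape.

\subsection{Tubes, rings, and bands}
Let $C$ be the complex obtained from $\Delta$ by deleting the two faces $F^-$ and $F^+$. We call $\partial F^-$ and $\partial F^+$ the \emph{left end} and the \emph{right end} of $C$. Let $\sigma$ be a $(d-1)$-simplex and let $S$ be its boundary.

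\begin{lemma}\label{lem:cylinder}
There is a PL homeomorphism $\|C\|\to S\times[0,1]$ that restricts to simplicial isomorphisms $\partial F^-\to S\times\{0\}$ and $\partial F^+\to S\times\{1\}$.
\end{lemma}
\begin{proof}
For $d=2$, the complex $C$ consists of two paths, each running from one end to the other. For $d\geq 3$, orient the two PL spheres $\|\Delta\|$ and $\partial(\sigma\times[0,1])$. Choose orientation-preserving simplicial isomorphisms $F^-\to\sigma\times\{0\}$ and $F^+\to\sigma\times\{1\}$. By Theorem \ref{thm:disc}, they extend to a PL homeomorphism between the spheres.
\end{proof}

Fix such a homeomorphism. It identifies both ends of $C$ with $S$, and so we can glue the right end of one copy of $C$ to the left end of another. A \emph{tube} consists of $\ell$ copies of $C$ glued in a row. A \emph{ring of length $N$}, where $N>\ell$, consists of $N$ copies glued in a circle. These are simplicial complexes, because no edge of $C$ joins its two ends. They come with PL homeomorphisms to $S\times[0,\ell]$ and $S\times(\R/N\Z)$, respectively.

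The copies of $C$ are called \emph{cells}. In a ring $X$, we denote by $X_i$ the cell that corresponds to $S\times[i,i+1]$, and by $X_{(i)}$ its left end. The marked edges of a tube or a ring are the copies of the edges in $E$. They avoid the ends of the cells, and so they are pairwise disjoint.

\begin{definition}
Let $X$ and $Y$ be vertex-disjoint rings of the same length $N$. Their \emph{band} is the following pure $(2d-1)$-dimensional subcomplex of $X*Y$:
\[
B=\bigcup\big\{X_i*Y_{i'}\ :\ i-i'\equiv r \pmod N \text{ for some } 2\leq r\leq \ell-1\big\}.
\]
The \emph{lower} and \emph{upper boundaries} of $B$ are
\[
B^-=\bigcup_{i-i'\equiv 2}\big(X_{(i)}*Y_{i'}\big)\cup\big(X_i*Y_{(i'+1)}\big),\qquad
B^+=\bigcup_{i-i'\equiv \ell-1}\big(X_{(i+1)}*Y_{i'}\big)\cup\big(X_i*Y_{(i')}\big).
\]
\end{definition}

Each ridge of $B$ lies in one or two facets, and the ridges that lie in only one are the facets of $B^-$ and $B^+$. We call them \emph{lower} and \emph{upper ridges}. Every facet of $B$ is connected, in the facet-ridge graph of $B$, to a facet containing a lower ridge and to a facet containing an upper ridge. To see this, fix the part of the facet that lies in $Y$ and walk along $X$ to the left or to the right.

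The next lemma is the reason for introducing bands. For $c\geq 1$, put
\[
D(c)=\dist_{\Delta^c}(F^-,F^+)-2\geq 0.
\]

\begin{lemma}\label{lem:crossing}
There is a $1$-Lipschitz function $\Psi$ on the facets of $B^c$ that equals $0$ on the facets containing a ridge in $(B^-)^c$ and equals $(\ell-3)D(c)$ on the facets containing a ridge in $(B^+)^c$.
\end{lemma}
\begin{proof}
Write $D=D(c)$. For a facet $\tau$ of $C^c$, let $\psi(\tau)=\min\{\dist_{\Delta^c}(F^-,\tau)-1,\,D\}$. This function is $1$-Lipschitz and takes values in $[0,D]$. It equals $0$ on the facets with a ridge in the left end and $D$ on the facets with a ridge in the right end. We use it on every cell.

A facet of $B^c$ has the form $\tau\cup\tau'$, where $\tau$ is a facet of $X_i^c$, $\tau'$ is a facet of $Y_{i'}^c$, and $i-i'\equiv r$ for a unique $r$ with $2\leq r\leq\ell-1$. Let
\[
\Psi_0(\tau\cup\tau')=(r-2)D+\psi(\tau)-\psi(\tau').
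\]
In a step to an adjacent facet, only one of $\tau$ and $\tau'$ changes. If it stays in its cell, then $\Psi_0$ changes by at most one. If it passes to a neighboring cell, then $r$ changes by one and $\psi$ jumps between $0$ and $D$, and these two changes cancel. Hence $\Psi_0$ is $1$-Lipschitz.

If $\tau\cup\tau'$ contains a ridge in $(B^-)^c$, then $r=2$, and $\psi(\tau)=0$ or $\psi(\tau')=D$. Thus $\Psi_0\leq 0$. If it contains a ridge in $(B^+)^c$, then $r=\ell-1$, and $\psi(\tau)=D$ or $\psi(\tau')=0$. Thus $\Psi_0\geq(\ell-3)D$. Truncating $\Psi_0$ to the interval $[0,(\ell-3)D]$ gives $\Psi$.
\end{proof}

\subsection{The shape of a band}
Let $\T$ be a circle, which we identify with $\R/N\Z$ by rescaling, and let
\[
W=(S*S)\times\T.
\]
Since $S*S$ is a sphere of dimension $2d-3$, the space $W$ is a closed connected orientable PL manifold of dimension $2d-2$. We regard $\|X\|$ and $\|Y\|$ as the subspaces $S\times\T$ of $W$ given by the first and the second copy of $S$, respectively. We now show that a band is a slab over $W$ whose thickness vanishes exactly along the two rings.

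\begin{lemma}\label{lem:slab}
There are a PL function $b:W\to[0,\infty)$ with zero set $\|X\|\cup\|Y\|$ and a PL homeomorphism
\[
\|B\|\longrightarrow\{(w,t)\in W\times\R\ :\ 0\leq t\leq b(w)\}
\]
that takes $\|B^-\|$ onto $W\times\{0\}$, takes $\|B^+\|$ onto the graph of $b$, and takes each point $w$ of $\|X\|\cup\|Y\|$ to $(w,0)$.
\end{lemma}
\begin{proof}
Unroll $X$ and $Y$ into two infinite complexes, each identified with $S\times\R$. Define $\tilde B$ and $\tilde B^\pm$ as above, with equalities in place of congruences. Since $N>\ell$, the space $\|B\|$ is the quotient of $\|\tilde B\|$ by the simultaneous shift by $N$.

Let $R\subset\R^2$ be the union of the squares $[i,i+1]\times[i',i'+1]$ with $2\leq i-i'\leq\ell-1$. In coordinates $(\theta,\theta')$, it is a strip bounded by two increasing staircases: $R^-$, on which $1\leq\theta-\theta'\leq 2$, and $R^+$, on which $\ell-1\leq\theta-\theta'\leq\ell$. The staircases are disjoint since $\ell\geq4$. Write a point of the join of the two infinite complexes as $(1-s)(x,\theta)+s(y,\theta')$, where $x,y\in S$ and $s\in[0,1]$. For $0<s<1$, this point lies in $\|\tilde B\|$ if and only if $(\theta,\theta')\in R$, and it lies in $\|\tilde B^\pm\|$ if and only if $(\theta,\theta')\in R^\pm$. Send it to the point $(z,\alpha,u)\in(S*S)\times\R\times\R$ given by
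\[
z=(1-s)x+sy,\qquad \alpha=(1-s)\theta+s\theta',\qquad u=(1-s)\theta .
\]
This map is PL: it is affine on the join of any two simplices on which $(x,\theta)$ and $(y,\theta')$ are affine. It is injective, since $z$ determines $s$, and then $(z,\alpha,u)$ determines all the coordinates that have a nonzero weight.

Fix $(z,\alpha)$. If $0<s<1$, the line $(1-s)\theta+s\theta'=\alpha$ has negative slope. It therefore meets $R$ in a nondegenerate segment running from a point of $R^-$ to a point of $R^+$, and $u$ increases along this segment. If $s\in\{0,1\}$, then exactly one point of $\|\tilde B\|$ lies over $(z,\alpha)$, and this point belongs to both boundaries.

Consequently, the image of $\|\tilde B\|$ is $\{u^-(z,\alpha)\leq u\leq u^+(z,\alpha)\}$, where the graph of $u^\pm$ is the image of $\|\tilde B^\pm\|$. Also, $u^-=u^+$ exactly when $s\in\{0,1\}$. The projection to $(z,\alpha)$ induces a PL bijection $\|B^\pm\|\to W$ of compact polyhedra, hence a PL homeomorphism, and so the functions $u^\pm$ are PL. Finally, the shift by $N$ adds $N$ to $\alpha$ and adds $(1-s)N$ to each of $u$, $u^-$, and $u^+$. Thus $t=u-u^-(z,\alpha)$ and $b=u^+-u^-$ descend to the quotient and have the required properties.
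\end{proof}

In two consecutive bands, the same tubes will appear in different orders and in different rings. The following lemma lets us match them up. Let $U$ be a finite disjoint union of tubes. We call a PL embedding $\|U\|\to W$ \emph{standard} if on each tube it has the form
\[
(x,\theta)\mapsto(\iota(x),\gamma(\theta)),
\]
where $\iota$ is one of the two inclusions of $S$ in $S*S$ and $\gamma:[0,\ell]\to\T$ is a PL embedding. Both $\iota$ and $\gamma$ may depend on the tube.

\begin{lemma}\label{lem:standard}
If $f,g:\|U\|\to W$ are standard embeddings, then there is a PL homeomorphism $h$ of $W$ with $h\circ f=g$. Furthermore, the complement of the image of $f$ is connected.
\end{lemma}
\begin{proof}
We first modify $f$. The arcs $\gamma$ of the tubes that use the first copy of $S$ are pairwise disjoint, and so they do not cover $\T$. Hence some orientation-preserving PL homeomorphism $\eta_0$ of $\T$ moves all of them into an open half-circle. Similarly, some $\eta_1$ moves the arcs of the remaining tubes into the opposite open half-circle. Let $\eta_s$, $s\in[0,1]$, be a PL isotopy from $\eta_0$ to $\eta_1$, and let $s(z)$ be the join parameter of $z\in S*S$. Composing $f$ with the PL homeomorphism $(z,\alpha)\mapsto(z,\eta_{s(z)}(\alpha))$, we may assume that the arcs of all the tubes are pairwise disjoint. We may assume the same for $g$.

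Let $\tau$ be a facet of $S$. Then $A=(S*\tau)\times[0,\ell]$ is a PL ball of dimension $2d-2$ that contains $S\times[0,\ell]$. Orient $A$ and $W$. On each tube, extend $f$ to an embedding of $A$ by mapping $\tau$ simplicially onto a facet of the copy of $S$ that the tube does not use. A transposition of two vertices of that copy reverses the orientation of $W$ and fixes the image of the tube. So we can choose the extension to preserve orientation. The images of these balls are disjoint, because the arcs are. Extend $g$ in the same way and apply Theorem \ref{thm:disc}.

For the last assertion, note that the image of $f$ has codimension $d-1\geq 2$ if $d\geq 3$. If $d=2$, it is a union of disjoint arcs in a torus.
\end{proof}

\section{Stacks of bands}
In this section we build many bands from a common supply of tubes. Two requirements must be met: no edge between different tubes may be used twice, and each tube must be used in consecutive bands.

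\subsection{Schedules}
\begin{definition}
A \emph{schedule} of length $L$ on a finite set $V$ is a sequence $Z_1,\dots,Z_L$ of directed cycles with vertices in $V$ such that
\begin{enumerate}
\item each cycle has even length at least $4$,
\item no directed edge belongs to two of the cycles, and
\item for each $v\in V$, the set of indices $j$ with $v\in Z_j$ is a nonempty interval.
\end{enumerate}
Two cycles are allowed to use the same edge in opposite directions.
\end{definition}

The next construction alternates between pairs within one group and pairs from two consecutive groups, as in \cite{EHRR}.

\begin{lemma}\label{lem:schedule}
For every even $m\geq 4$, there is a schedule with $|V|=m^2$ and $L=2m^2-3m$.
\end{lemma}
\begin{proof}
Split $V$ into sets $V_1,\dots,V_m$ of size $m$. By Walecki's theorem (see \cite{Alspach}), the complete graph on $V_i$ contains $m/2-1$ edge-disjoint Hamiltonian cycles. Taking each of them in both directions gives $m-2$ directed cycles on $V_i$.

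For $i<m$, write $V_i=\{a_k: k\in\Z/m\Z\}$ and $V_{i+1}=\{a'_k:k\in\Z/m\Z\}$. For each $t\in\Z/m\Z$, the edges $a_k\to a'_{k+t}\to a_{k+1}$ form a directed Hamiltonian cycle on $V_i\cup V_{i+1}$. These $m$ cycles have no directed edge in common.

List the cycles on $V_1$, then those on $V_1\cup V_2$, then those on $V_2$, and so on. This is a schedule of length $m(m-2)+(m-1)m$.
\end{proof}

Fix a schedule $Z_1,\dots,Z_L$ on $V$, and take vertex-disjoint tubes $T_v$, $v\in V$.

\begin{definition}
Let $Z_j$ be the cycle $v_0\to v_1\to\dots\to v_{2q-1}\to v_0$. Form one ring from $T_{v_0},T_{v_2},\dots,T_{v_{2q-2}}$ and another from $T_{v_1},T_{v_3},\dots,T_{v_{2q-1}}$, in these orders, by inserting a new cell after each tube. Both rings have length $q(\ell+1)$. Index their cells so that $T_{v_{2a}}$ and $T_{v_{2a+1}}$ lie over the interval $[a(\ell+1),\,a(\ell+1)+\ell]$. Let $B_j$ be the band of these two rings, with the first ring in the role of $X$.

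The vertices of the inserted cells that do not lie in their ends are new, and they are not used in any other band. The \emph{stack} of the schedule is the complex $K=B_1\cup\dots\cup B_L$.
\end{definition}

\begin{lemma}\label{lem:intersection}
For $j\neq k$, the complex $B_j\cap B_k$ is the union of the tubes $T_v$ with $v\in Z_j\cap Z_k$. In particular, $B_j$ and $B_k$ have no common ridge.
\end{lemma}
\begin{proof}
Assign to each vertex of a tube a \emph{position} in $[0,\ell]$. The position is $i$ if the vertex lies in $S\times\{i\}$ for an integer $i$, and it is $i+1/2$ if the vertex lies in $S\times(i,i+1)$. We claim that if an edge of $B_j$ joins vertices of different tubes, then the two positions are different, and $Z_j$ contains the directed edge from the tube with the larger position to the tube with the smaller one.

Since no edge of a cell joins its two ends, the two tubes lie in different rings. Say the edge joins a vertex of $T_{v_{2a}}$ in position $\xi$ to a vertex of $T_{v_{2a'+1}}$ in position $\xi'$. By the definition of a band,
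\[
(a-a')(\ell+1)+\xi-\xi'\equiv t\pmod{q(\ell+1)}\qquad\text{for some }t\in[1,\ell].
\]
As $|\xi-\xi'|\leq\ell$, there are two possibilities. Either $\xi-\xi'=t>0$ and $a\equiv a'\pmod q$, or $\xi-\xi'=t-(\ell+1)<0$ and $a\equiv a'+1\pmod q$. In the first case $v_{2a}\to v_{2a'+1}$ is an edge of $Z_j$, and in the second case $v_{2a'+1}\to v_{2a}$ is. This proves the claim.

All the vertices of a common face of $B_j$ and $B_k$ lie in tubes $T_v$ with $v\in Z_j\cap Z_k$. By the claim and condition 2 in the definition of a schedule, they lie in a single tube. Such a face is a face of that tube, again because no edge of an inserted cell joins its two ends. The reverse inclusion is clear. Finally, tubes have dimension $d-1$, while ridges have dimension $2d-2>d-1$.
\end{proof}

\subsection{Embedding a stack in a sphere}
We want the bands to appear in the order $B_1,\dots,B_L$ in every $(2d-1)$-sphere that contains them. To force this, we enlarge $K$ slightly.

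\begin{definition}
For $0\leq j\leq L$, let $\mathcal R_j$ consist of the upper ridges of $B_j$ (if $j\geq1$) and the lower ridges of $B_{j+1}$ (if $j<L$). Introduce a new vertex $o_j$ for each $j$ and a new vertex $p_\rho$ for each $\rho\in\mathcal R_j$. Let $K^*$ be obtained from $K$ by adding the simplices $\rho\cup\{p_\rho\}$ and the edges $\{p_\rho,o_j\}$, for all $j$ and all $\rho\in\mathcal R_j$.
\end{definition}

\begin{proposition}\label{prop:embedding}
The complex $K^*$ is a subcomplex of a PL $(2d-1)$-sphere.
\end{proposition}
\begin{proof}
The manifold $W$ is the boundary of a regular neighborhood of $\T$ in the $(2d-1)$-sphere $(S*S)*\T$, and so it has a PL bicollar there. By Theorem \ref{thm:AP}, it thus suffices to find a PL embedding of $\|K^*\|$ in $W\times\R$.

\smallskip\noindent{\bf Step 1: aligning the bands.}
By Lemma \ref{lem:slab}, each $\|B_j\|$ is identified with a slab $\{0\leq t\leq b_j(w)\}$. Let $\pi_j:\|B_j\|\to W$ be the resulting projection, and let $U_j=B_j\cap B_{j+1}$ for $1\leq j<L$. The restrictions of $\pi_j$ and $\pi_{j+1}$ to $\|U_j\|$ are standard embeddings. By Lemma \ref{lem:standard}, we can compose $\pi_2,\pi_3,\dots,\pi_L$, one after another, with PL homeomorphisms of $W$ so that
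\[
\pi_j=\pi_{j+1}\quad\text{on }\|U_j\|\qquad\text{for all }1\leq j<L.
\]
We transport the functions $b_j$ by the same homeomorphisms. Then $b_j$ still vanishes exactly on the images of the two rings of $B_j$, and $W\setminus\pi_j(\|U_j\|)$ is connected.

\smallskip\noindent{\bf Step 2: embedding $K$.}
For $1\leq j<L$, choose a nonnegative PL function $\delta_j$ on $W$ with zero set $\pi_j(\|U_j\|)$. Let $\delta_0=\delta_L=1$. Define PL functions $h_j$ on $W$ by
\[
h_1=0,\qquad h_{j+1}=h_j+b_j+\delta_j\quad(1\leq j\leq L).
\]
Raise the $j$th slab by $h_j$, so that $\|B_j\|$ becomes $\{h_j(w)\leq t\leq h_j(w)+b_j(w)\}$.

These embeddings of the bands agree on their intersections. Indeed, by Lemma \ref{lem:intersection}, a point of $\|B_j\|\cap\|B_k\|$ with $j<k$ lies in a tube $T_v$ with $v\in Z_j\cap Z_k$. By condition 3, $v$ belongs to all of $Z_j,\dots,Z_k$. Hence $\pi_j,\dots,\pi_k$ take this point to the same $w\in W$, and all of $b_j,\dots,b_k$ and $\delta_j,\dots,\delta_{k-1}$ vanish at $w$.

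The resulting PL map on $\|K\|$ is injective. Suppose that $p\in\|B_j\|$ and $p'\in\|B_k\|$, where $j<k$, have the same image $(w,t)$. Then $\delta_j(w)=\dots=\delta_{k-1}(w)=0$. Since $\delta_j(w)=0$, some point of $\|U_j\|$ lies over $w$. Since $b_j(w)=b_{j+1}(w)=0$, it is the only point of $\|B_j\|$ over $w$ and also the only point of $\|B_{j+1}\|$ over $w$. So $p\in\|B_{j+1}\|$. Repeating this argument gives $p\in\|B_k\|$, and hence $p=p'$.

\smallskip\noindent{\bf Step 3: embedding $K^*$.}
For $0\leq j\leq L$, consider the \emph{gap}
\[
G_j=\{(w,t)\ :\ h_{j+1}(w)-\delta_j(w)<t<h_{j+1}(w)\}.
\]
The gaps are disjoint open sets that miss $\|K\|$. The floor of $G_j$ is $\|B_j^+\|$ if $j\geq 1$, and its ceiling is $\|B_{j+1}^-\|$ if $j<L$.

A ridge $\rho\in\mathcal R_j$ has vertices in both rings of its band. Therefore $\delta_j$ is positive over the relative interior of $\rho$. Let $\epsilon_\rho$ be a small positive multiple of the minimum of the barycentric coordinates on $\rho$. Since $\epsilon_\rho$ and $\delta_j$ are PL, we can choose the multiple so that $\epsilon_\rho\leq\delta_j/3$ over $\rho$. Push each point of $\rho$ vertically into the gap by all the distances between $0$ and $\epsilon_\rho$. The set swept out is a PL cone over $\rho$, and we use it as the image of the simplex $\rho\cup\{p_\rho\}$. These cones meet $\|K\|$ only in their bases, and they meet one another only in common faces of their bases.

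Join each apex $p_\rho$ by a vertical segment to the middle third of $G_j$. This middle third is open and misses the cones. It is connected, because the set $\{\delta_j>0\}$ is. Place $o_j$ in it, and continue the segments to $o_j$ by PL arcs. As $2d-1\geq 3$, by general position these arcs can be chosen to be embedded and to meet only at $o_j$. This embeds the edges $\{p_\rho,o_j\}$ and completes the proof.
\end{proof}

\section{Diameters of spheres}
We are now ready to show that doubling $d$ almost doubles the slope.

\begin{theorem}\label{thm:doubling}
Let $d\geq2$ and $\lambda>0$. If there is a marked $(d-1)$-sphere of slope at least $\lambda$, then for every $\varepsilon>0$ there is a marked $(2d-1)$-sphere of slope at least $2\lambda-\varepsilon$.
\end{theorem}
\begin{proof}
Let $(\Delta,E,F^-,F^+)$ be the given marked sphere. Take $\ell\geq 4$ and a schedule of length $L$ on a set $V$, and form $K$ and $K^*$ as in Section 4. By Proposition \ref{prop:embedding}, there is a PL $(2d-1)$-sphere $\Sigma_0$ that contains $K^*$.

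\smallskip\noindent{\bf Step 1: every band separates $o_0$ from $o_L$.}
Fix $j$ with $1\leq j\leq L$. By Lemma \ref{lem:slab}, $B_j^-$ triangulates the closed manifold $W$. Hence its facets form a cycle modulo $2$, and this cycle is a boundary in $\Sigma_0$. In other words, the facets of $\Sigma_0$ can be colored with two colors so that adjacent facets have different colors if and only if their common ridge lies in $B_j^-$.

In a PL sphere, the facets that contain a given face are connected to each other through ridges that contain this face. So if the face is not in $B_j^-$, then these facets all have the same color. Apply this to $o_k$, to $p_\rho$, and to the edge $\{p_\rho,o_k\}$. We find that for each $k$, all the facets $\rho\cup\{p_\rho\}$ with $\rho\in\mathcal R_k$ have the same color. We call it the color of $o_k$.

Each facet of $B_k$ is connected within $B_k$ to a lower ridge and to an upper ridge. A ridge that lies in two facets of $B_k$ is not in $B_j^-$, and neither is an upper ridge of $B_k$. For $k\neq j$ this follows from Lemma \ref{lem:intersection}, and for $k=j$ it follows from the definition of a band. Hence all the facets of $B_k$ have the color of $o_k$. A lower ridge of $B_k$ lies in $B_j^-$ exactly when $k=j$. Consequently, $o_{k-1}$ and $o_k$ have different colors exactly when $k=j$.

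Call the color of $o_0$ \emph{$j$-early} and the other color \emph{$j$-late}. We have shown that $o_L$ and all the facets of $B_j$ are $j$-late.

\smallskip\noindent{\bf Step 2: the marked sphere.}
Choose one facet $\rho\cup\{p_\rho\}$ with $\rho\in\mathcal R_0$. By stacking $2d$ times inside it, create a facet $\hat F^-$ all of whose vertices are new. In the same way, create a facet $\hat F^+$ inside a facet $\rho\cup\{p_\rho\}$ with $\rho\in\mathcal R_L$. Let $\Sigma$ be the resulting sphere. It still contains $K$. Let $\hat E$ be the set of marked edges of all the cells in $K$. Then $(\Sigma,\hat E,\hat F^-,\hat F^+)$ is a marked $(2d-1)$-sphere. There are $\ell|V|$ cells in the tubes and at most $|V|$ inserted cells in each band, so
\begin{equation}\label{eq:edges}
|\hat E|\leq(\ell+L)\,|V|\,|E|.
\end{equation}

\smallskip\noindent{\bf Step 3: the distance from $\hat F^-$ to $\hat F^+$.}
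Fix $c\geq 1$ and put $\Lambda=(\ell-3)D(c)$. The sphere $\Sigma^c$ is a subdivision of $\Sigma_0$, and it contains each $B_j^c$. Its facets inherit the colors from Step 1. For each $j$, let $\Psi_j$ be the function on the facets of $B_j^c$ given by Lemma \ref{lem:crossing}. Extend it to all the facets $F$ of $\Sigma^c$ by
\[
\Phi_j(F)=\begin{cases}
0&\text{if $F$ is $j$-early},\\
\Psi_j(F)&\text{if }F\in B_j^c,\\
\Lambda&\text{if $F$ is $j$-late and }F\notin B_j^c.
\end{cases}
\]

Let $F$ and $F'$ be adjacent facets of $\Sigma^c$. If neither is in $B_j^c$, then their common ridge is not in $B_j^c$, and so they have the same color and the same value of $\Phi_j$. Suppose that $F\in B_j^c$ and $F'\notin B_j^c$. If their common ridge is in $(B_j^-)^c$, then $F'$ is $j$-early and both values are $0$. Otherwise the ridge is in $(B_j^+)^c$, the facet $F'$ is $j$-late, and both values are $\Lambda$.

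Thus $\Phi_j$ changes only in steps between two facets of $B_j^c$, and then by at most one. Different bands have no common facet, so $\Phi_1+\dots+\Phi_L$ is $1$-Lipschitz. By Step 1, this sum equals $0$ on $\hat F^-$ and $L\Lambda$ on $\hat F^+$. Therefore
\begin{equation}\label{eq:distance}
\dist_{\Sigma^c}(\hat F^-,\hat F^+)\geq L(\ell-3)\big(\dist_{\Delta^c}(F^-,F^+)-2\big).
\end{equation}

By \eqref{eq:edges} and \eqref{eq:distance}, the slope of the new marked sphere is at least
\[
\frac{L}{|V|}\cdot\frac{\ell-3}{\ell+L}\cdot\lambda .
\]
For the schedule of Lemma \ref{lem:schedule}, $L/|V|=2-3/m$. Choosing first $m$ and then $\ell$ sufficiently large proves the theorem.
\end{proof}

Iterating this theorem yields our main result.

\begin{theorem}\label{thm:main}
Let $d\geq 2$, and let $2^k$ be the largest power of two that does not exceed $d$. Then
\[
\liminf_{n\to\infty}\frac{H(d,n)}{n}\geq 2^{k-2}>\frac d8 .
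\]
In particular, there is no constant $C$ such that $H(d,n)\leq Cn$ for all $d$ and $n$.
\end{theorem}
\begin{proof}
Start with the marked $1$-sphere of slope $1/2$ from Section 2.3, and apply Theorem \ref{thm:doubling} $k-1$ times. For every $\varepsilon>0$, this gives a marked $(2^k-1)$-sphere of slope at least $2^{k-2}-\varepsilon$. By \eqref{eq:slope}, the first inequality holds for $d=2^k$. For $2^k<d<2^{k+1}$, suspend $d-2^k$ times; this adds a bounded number of vertices and does not decrease the diameter. The second inequality holds because $2^k>d/2$.
\end{proof}

\begin{remark}
The same lower bound holds for triangulations of any fixed closed connected PL manifold $M$ of dimension $d-1$. Take the connected sum of one of our spheres with a fixed triangulation of $M$. Sending all the facets of the latter to the facet that was removed from the sphere shows that the diameter drops by at most a constant.
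\end{remark}

\section{Open problems}
By Theorem \ref{thm:main} and Larman's bound, for every $d\geq 2$ we have
\[
\frac d8<\liminf_{n\to\infty}\frac{H(d,n)}{n}\leq\limsup_{n\to\infty}\frac{H(d,n)}{n}\leq 2^{d-1}.
\]
If H\"ahnle's conjecture holds, then the lower bound has the right order of magnitude. Our method cannot improve this order, since it gains at most a factor of two each time $d$ is doubled.

\begin{problem}
Is $H(d,n)=O(dn)$?
\end{problem}

Our argument requires $n$ to be large in terms of $d$, and it gives no useful estimate of how large. The reason is that we do not control the size of the sphere provided by Theorem \ref{thm:AP}. A more economical completion of the stack might answer the next question.

\begin{problem}
Is there a $\delta>0$ such that $\max_d H(d,n)\geq n^{1+\delta}$ for all sufficiently large $n$?
\end{problem}

The Hirsch bound holds for $2$-spheres. By Theorem \ref{thm:main}, it fails for $7$-spheres, and $3$-spheres come within $o(n)$ of it.

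\begin{problem}
Does the Hirsch bound fail for some $3$-sphere?
\end{problem}

Finally, stellar subdivisions preserve polytopality. Hence if a marked sphere $\Delta$ is the boundary of a polytope, then so are all the spheres $\Delta^c$. A positive answer to the second part of the following problem would therefore disprove the linear Hirsch conjecture for polytopes.

\begin{problem}
Are there shellable marked spheres of arbitrarily large slope? Are there polytopal ones?
\end{problem}

\end{document}
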